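\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[The Lebesgue decomposition of polynomials in free variables]{The Lebesgue decomposition of the distribution of a polynomial in free random variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the distribution of a selfadjoint polynomial, with scalar or matrix coefficients, in free selfadjoint random variables with arbitrary distributions. Outside a finite set, it is a finite sum of algebraic images of the given distributions and of densities which are locally H\"older continuous with exponent $1/3$ and analytic wherever positive. In particular, it has a singular continuous part only if one of the variables does. For scalar coefficients we determine exactly when such a part occurs. We deduce that a polynomial which involves at least two variables has an absolutely continuous distribution whenever the variables have no atoms. The exponent $1/3$ is optimal for the free additive convolution.
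\end{abstract}

\maketitle

\section{Introduction}

The joint distribution of free random variables, in the sense of Voiculescu, is determined by their individual distributions; see \cite{VDN}. Let $X_1,\dots,X_r$ be free selfadjoint operators affiliated with a von Neumann algebra $\cM$ carrying a faithful normal tracial state $\tau$, and let $\mu_1,\dots,\mu_r$ be their distributions. Write $\CC\langle x\rangle$ for the algebra of polynomials in noncommuting selfadjoint indeterminates $x_1,\dots,x_r$. To each selfadjoint $P\in M_\ell(\CC\langle x\rangle)$ corresponds a probability measure $\mu_P$ on $\RR$, the distribution of $P(X_1,\dots,X_r)$ with respect to the normalized trace. The polynomial $x_1+x_2$ gives the free additive convolution $\mu_1\boxplus\mu_2$ of \cite{BV93}.

For this polynomial the Lebesgue decomposition is known. Bercovici and Voiculescu \cite{BV98} found the atoms. Belinschi \cite{Bel08} proved that, if neither measure is a point mass, $\mu_1\boxplus\mu_2$ has no singular continuous part, and its absolutely continuous part is carried by an open set on which the density is analytic. Boundedness and continuity of the density were treated in \cite{Bel14,BBH1}, and multiplicative convolutions in \cite{Ji,BBH2}. Finer local information is available for special classes of measures: see Biane \cite{Biane} when one measure is semicircular, and \cite{BES,Mor} for measures of Jacobi type.

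For a general polynomial, $\mu_P$ can be computed by operator-valued subordination \cite{BMS}, and its atoms are understood \cite{SS,BBL,ACSY}. Results on the continuous part have required restrictions on the variables. If the $\mu_j$ have algebraic Cauchy transforms, so does $\mu_P$, by work of Shlyakhtenko and Skoufranis \cite{SS} in the semicircular case and of Anderson \cite{And} in general. For tuples with a dual system, Charlesworth and Shlyakhtenko \cite{CS} showed that $\mu_P$ is not purely singular when $P$ is nonconstant, and that it is absolutely continuous when $P$ is also homogeneous in each variable. Certain linear pencils are treated in \cite{MSY}. Under finite free Fisher information the distribution function of $\mu_P$ is H\"older continuous \cite{BM}. For semicircular variables and non-composite $P$, stability of the associated Dyson equation outside a finite set was recently obtained in \cite{Bulk}. To our knowledge, it has remained open whether a polynomial in free variables with absolutely continuous distributions can have a singular continuous part.

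In this paper we remove all restrictions on $P$ and on the $\mu_j$, which may have atoms, singular continuous parts and unbounded supports. Theorem \ref{main} states that, outside a finite set, $\ell\mu_P$ is a finite sum of terms of two kinds. Those of the first kind are pullbacks of the $\mu_j$ by algebraic functions. Those of the second kind have densities which are locally $1/3$-H\"older and analytic wherever positive. Theorem \ref{scalar} shows that for $\ell=1$ the first kind is absent, unless $P$ has the distribution of a polynomial in one of the $X_j$ for an algebraic reason. This extends the point mass exception in Belinschi's theorem, and it settles the question above (Corollary \ref{ac}). For $\mu_1\boxplus\mu_2$ we identify the finite set and obtain the optimal H\"older exponent for arbitrary measures (Corollary \ref{sum}). Our results use freeness, and say nothing about the more general tuples of \cite{CS,MSY,BM}.

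We replace the subordination functions by a decomposition of a finite dimensional space, which we call a splitting. It is a matrix version of the centering device of Haagerup \cite{Haa}, used by Lehner \cite{Leh} to compute spectra. To construct it we use projections familiar from proofs of the Atiyah property, as in \cite{SS}. Splittings stay in a compact set under a stability condition modelled on that of King \cite{King}, and the general case is reduced to the stable one by a factorization over a field of algebraic functions. The passage from a derivative bound to the exponent $1/3$ follows \cite{Biane} and \cite{AEK}.

Section 2 collects the results that we quote, together with two algebraic lemmas. Section 3 studies the boundary behaviour of splittings, Section 4 contains the factorization, and the main result is proved in Section 5.

\section{Preliminary results}

We may assume that $r\ge2$ and that the $X_j$ generate $\cM$. Let $\cM_j$ be the von Neumann algebra generated by $X_j$, let $K_j$ be the support of $\mu_j$, and put $\tau_n=\Tr\otimes\tau$ on $M_n(\cM)$. Since $M_n(\cM)$ is finite, the square factors of an invertible product are invertible, and so are the square diagonal blocks of an invertible block triangular matrix.

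The Cauchy transform $G_\sigma(z)=\int(z-t)^{-1}d\sigma(t)$ of a finite measure on $\RR$ is locally integrable on $\CC$, and $\bar\partial G_\sigma=\pi\sigma$ in the sense of distributions. A dot always denotes $d/dz$.

Unbounded variables are handled by truncation. Fix $c_j\in K_j$. For $R>0$ let $\varphi_j^R(t)=t$ if $|t|\le R$ and $\varphi_j^R(t)=c_j$ otherwise, and put $X_j^R=\varphi_j^R(X_j)$. The trace of the support of $P(X^R)-P(X)$ tends to zero as $R\to\infty$. Hence the distribution function of $P(X^R)$ converges uniformly to that of $P(X)$.

We quote three theorems. They are due to Brown \cite{Brown}, to Shlyakhtenko and Skoufranis \cite{SS}, and to Vol\v ci\v c \cite{Vol}, respectively.

\begin{theorem}\label{brown}
If $z\mapsto B(z)\in M_n(\cM)$ is holomorphic, then $u(z)=\tau_n(\log|B(z)|)$ is subharmonic. Where $B$ is invertible, $2\partial u=\tau_n(B^{-1}\dot B)$.
\end{theorem}

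\begin{theorem}\label{noatoms}
If the $X_j$ are bounded, the $\mu_j$ have no atoms, and $P\in\CC\langle x\rangle$ is selfadjoint and nonconstant, then $\mu_P$ has no atoms.
\end{theorem}

A nonconstant polynomial is \emph{irreducible} if it is not a product of two nonconstant polynomials. It is \emph{composite} if it equals $q(Q)$ for some $Q\in\CC\langle x\rangle$ and some $q\in\CC[t]$ of degree at least two.

\begin{theorem}\label{bertini}
If $P\in\CC\langle x\rangle$ is nonconstant and not composite, then $P-z$ is irreducible for all but finitely many $z\in\CC$.
\end{theorem}

The next lemma belongs to Cohn's factorization theory. We use the facts that, for any field $F$, the right ideals of $F\langle x\rangle$ are free and $F\langle x\rangle$ embeds in a skew field \cite{Cohn}.

\begin{lemma}\label{atom}
Let $f\in F\langle x\rangle$ be irreducible. If $f\oplus I_{n-1}$ is a product of square matrices over $F\langle x\rangle$, then at most one factor is not invertible.
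\end{lemma}

\begin{proof}
Write $A=F\langle x\rangle$. One-sided inverses of square matrices over $A$ are two-sided, so it suffices to treat a product $C_1C_2$. Both factors are injective on $A^n$. The module $C_1A^n$ contains $fA\oplus A^{n-1}$, so it equals $\mathfrak a\oplus A^{n-1}$ for a right ideal $\mathfrak a$ containing $f$. Comparing ranks, we get $\mathfrak a=aA$, and thus $f=ab$. If $a$ is constant, then $C_1$ is onto. If $b$ is constant, then $C_1A^n=C_1C_2A^n$, so $C_2$ is onto.
\end{proof}

We use Higman's linearization in a form in which each column contains only one variable.

\begin{lemma}\label{lin}
For $P\in M_\ell(\CC\langle x\rangle)$ there are integers $n=k_1+\dots+k_r$, matrices $N_j\in M_{n\times k_j}(\CC[t,z])$ and $U_1,U_2\in GL_n(\CC\langle x\rangle)$ such that
$$B(z):=[N_1(x_1,z)\ \cdots\ N_r(x_r,z)]=U_1\big((P-z)\oplus I\big)U_2 .$$
\end{lemma}

\begin{proof}
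Repeated use of the identity
$$\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}a+bc&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-c&1\end{pmatrix}=\begin{pmatrix}a&b\\-c&1\end{pmatrix}$$
transforms $(P-z)\oplus I$, by elementary operations not involving $z$, into a matrix $L=L_1(x_1,z)+L_2(x_2)+\dots+L_r(x_r)$. Let $B$ be the matrix of the map
$$(v_1,\dots,v_r)\mapsto\Big(\sum\nolimits_j L_jv_j,\ v_2-v_1,\dots,v_r-v_1\Big).$$
The substitution $v_j=v_1+w_j$ for $j\ge2$, followed by row operations, turns $B$ into $L\oplus I$. These operations do not involve $z$ either.
\end{proof}

\section{Boundary behaviour of splittings}

In this section $V=\CC^n$. Statements about a function of $t$ with index $j$ are meant $\mu_j$-almost everywhere.

\begin{definition}
A \emph{configuration} $p$ consists of measurable families of subspaces $p_j(t)\subset V$, $1\le j\le r$, of constant dimensions $k_j\ge0$ with $\sum k_j=n$. The \emph{defect} of a subspace $U\subset V$ is
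$$\df_p(U)=\sum_j\int\dim(p_j(t)\cap U)\,d\mu_j(t)-\dim U .$$
We call $p$ \emph{stable} if $\df_p(U)<0$ for all $U\ne0,V$.

A \emph{splitting} of $p$ is a family $\theta$ of idempotents $\theta_j\in M_n(\CC)$, with $\sum\theta_j=1$ and $\theta_i\theta_j=0$ for $i\ne j$, which has the following properties.
\begin{enumerate}
\item $V=p_j(t)\oplus\ker\theta_j$. We write $J_j(t)=\theta_j+\alpha_j(t)$ for the idempotent with range $p_j(t)$ and kernel $\ker\theta_j$, so that $\alpha_j=(1-\theta_j)\alpha_j\theta_j$.
\item The function $\alpha_j$ is square integrable, and $\int\alpha_j\,d\mu_j=0$.
\item There is an inner product $h$ on $V$, called \emph{adapted}, for which the $\theta_j$ are selfadjoint and $\int\alpha_j^*\alpha_j\,d\mu_j\le\theta_j$.
\end{enumerate}
We put $Y_j=\ran\theta_j$, and normalize $h$ so that its Gram matrix has trace one.
\end{definition}

For orientation, the polynomial $x_1+x_2$ leads to the lines $p_1(t)=\CC(t-z,1)$ and $p_2(t)=\CC(t,-1)$. The usual subordination functions $\omega_1,\omega_2$ then give $\ker\theta_1=\CC(\omega_1(z)-z,1)$ and $\ker\theta_2=\CC(\omega_2(z),-1)$.

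\begin{proposition}\label{exist}
Let $N_j\colon K_j\to M_{n\times k_j}(\CC)$ be bounded and measurable, and suppose that $B=[N_1(X_1)\ \cdots\ N_r(X_r)]\in M_n(\cM)$ is invertible. Put $\Pi_j=Be_jB^{-1}$, where $e_j$ is the coordinate projection on the $j$-th group of columns.
\begin{enumerate}
\item The subspaces $p_j(t)=\ran N_j(t)$ form a configuration, and $\theta_j=(\mathrm{id}\otimes\tau)\Pi_j$ is a splitting of it. The conditional expectation of $\Pi_j$ onto $M_n(\cM_j)$ is $J_j(X_j)$.
\item If $\df_p(U)\ge0$, there are integers $k_j'$ with sum $\dim U$ such that $\dim(p_j(t)\cap U)=k_j'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Invertibility of $B$ makes $N_j(t)$ injective, so $p$ is a configuration. Let $H=L^2(\cM)$, and identify $V$ with $V\otimes1\subset V\otimes H$. Let $Q_0$ be the projection of $H$ onto $\CC1$. Let $Q_j$ be the projection onto the closed span of the alternating products of centered elements whose last factor lies in $\cM_j$. Put $Q_{ij}=Q_j$ for $i\ne j$, and $Q_{jj}=Q_j+Q_0$. Then $Q_{ij}$ commutes with the left action of $\cM_i$, so it preserves $\ran\Pi_i=N_i(X_i)(\CC^{k_i}\otimes H)$. For $v\in V$ we have $\sum_iQ_{ij}\Pi_iv=Q_jv+Q_0\Pi_jv=\theta_jv$. The ranges of the $\Pi_i$ form a direct sum, and therefore
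\begin{equation}\label{Q}
\Pi_i\theta_jv=Q_{ij}\Pi_iv .
\end{equation}
Applying $Q_0$ gives $\theta_i\theta_j=\delta_{ij}\theta_j$. Clearly $\sum\theta_j=1$ and $\Tr\theta_j=k_j$.

Define $J_j(X_j)$ as the conditional expectation of $\Pi_j$. It has the form $N_j(X_j)W$ with $W$ a matrix over $\cM_j$, and $J_jN_j=N_j$. Thus $J_j(t)$ is a bounded family of idempotents with range $p_j(t)$ and mean $\theta_j$. For $i\ne j$, \eqref{Q} shows that $\Pi_j\theta_iv$ is orthogonal to $V\otimes L^2(\cM_j)$. Hence $J_j\theta_i=0$, and $\ker J_j(t)=\ker\theta_j$ by a dimension count.

It remains to find an adapted inner product. Let $T=\sum J_j(X_j)$. Then $B=T[\theta_1N_1(X_1)\ \cdots\ \theta_rN_r(X_r)]$, so $T$ is invertible. From $\theta_j\Pi_jT=\theta_jJ_j=\theta_j$ we get $T^{-1}=\sum\theta_j\Pi_j$. By \eqref{Q},
\begin{equation}\label{last}
T^{-1}y\in y+V\otimes Q_jH\qquad(y\in Y_j).
\end{equation}
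Give $V$ an auxiliary inner product making the $Y_j$ orthogonal, and set $h(v,w)=\langle T^{-1}v,T^{-1}w\rangle$. By \eqref{last}, the $Y_j$ are orthogonal for $h$. For $y\in Y_j$ write $\alpha_j(t)y=\sum_af_a(t)w_a$, a finite sum in which $w_a\in\ker\theta_j$ and the $f_a$ are bounded, centered and orthonormal in $L^2(\mu_j)$. Since $Ty=y+\alpha_j(X_j)y$, we have
$$T^{-1}y=y-\sum\nolimits_a(T^{-1}w_a)f_a(X_j).$$
By \eqref{last}, $T^{-1}w_a\in V\otimes(1-Q_j)H$. By freeness the terms on the right are therefore orthogonal, and
$$|y|_h^2=|y|^2+\sum\nolimits_a|w_a|_h^2=|y|^2+\int|\alpha_j(t)y|_h^2\,d\mu_j(t).$$
This proves (1).

For (2), the family $p_j(t)\cap U$ defines a closed right $\cM$-submodule of $\ran\Pi_j\cap(U\otimes H)$, of von Neumann dimension $\int\dim(p_j(t)\cap U)\,d\mu_j$. The sum of these submodules is direct and closed. If $\df_p(U)\ge0$, it must be all of $U\otimes H$. Then $\Pi_j$ preserves $U\otimes H$, so $J_j(t)$ and $\theta_j$ preserve $U$. As they have the same kernel, $p_j(t)\cap U=J_j(t)U$ has dimension $k_j'=\dim\theta_jU$.
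\end{proof}

\begin{lemma}\label{defect}
Let $p$ and $q$ be configurations with the same dimensions $k_j$.
\begin{enumerate}
\item If $\gamma\in M_n(\CC)$ and $\gamma q_j(t)\subset p_j(t)$ for all $j$, then $\df_p(\ran\gamma)+\df_q(\ker\gamma)\ge0$.
\item If $p$ is stable, a matrix preserving all the $p_j(t)$ is scalar. If, in addition, $\theta$ is a splitting of $p$, then only $0$ and $V$ are invariant under all the $\theta_j$ and $\alpha_j(t)$.
\item If $q$ has a splitting, then $\df_q(U)\le0$ for every $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows by integrating and summing the inequalities
$$\dim(p_j(t)\cap\ran\gamma)\ge k_j-\dim(q_j(t)\cap\ker\gamma).$$
For the first assertion of (2), apply (1) with $q=p$ to the matrix minus one of its eigenvalues. For the second, an invariant subspace $U$ satisfies $\dim(p_j(t)\cap U)\ge\dim J_j(t)U=\dim\theta_jU$, so $\df_p(U)\ge0$.

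To prove (3), use an adapted inner product, and let $P_U$ be the orthogonal projection onto $U$. It suffices to show that
\begin{equation}\label{ineq}
\int\dim(q_j(t)\cap U)\,d\mu_j(t)\le\Tr(\theta_jP_U).
\end{equation}
Put $Y=\theta_jU$ and $Z=\ker\theta_j\ominus(U\cap\ker\theta_j)$. Then $U$ is the orthogonal sum of $U\cap\ker\theta_j$ and the graph of a linear map $D\colon Y\to Z$. Hence $\Tr(\theta_jP_U)=\Tr(1+D^*D)^{-1}$. Let $A(t)\colon Y\to Z$ be the compression of $\alpha_j(t)$. Then $\int A\,d\mu_j=0$, $\int A^*A\,d\mu_j\le1$, and $q_j(t)\cap U$ is isomorphic to $\ker(D-A(t))$.

Every square matrix $\Xi$ satisfies $\rank\Xi\ge2\Re\Tr\Xi-\Tr\Xi^*\Xi$, as one sees by expanding the squared Hilbert--Schmidt distance from $\Xi$ to its range projection. Take $\Xi=(D-A(t))W$, where $W=(1+D^*D)^{-1}D^*$, and integrate. This gives
\begin{align*}
\int\rank(D-A)\,d\mu_j&\ge2\Tr(DW)-\Tr\big(W^*(1+D^*D)W\big)\\
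&=\Tr(DW)=\dim Y-\Tr(1+D^*D)^{-1},
\end{align*}
which is \eqref{ineq}.
\end{proof}

The following compactness lemma is what excludes a singular part.

\begin{lemma}\label{compact}
Let $p$ be stable, and let $p^{(\nu)}$ be configurations with $p_j^{(\nu)}(t)\to p_j(t)$. Let $\theta^{(\nu)}$ be a splitting of $p^{(\nu)}$, with adapted inner product $h_\nu$. Then, along a subsequence, $\theta^{(\nu)}$ converges to a splitting $\theta$ of $p$, the $h_\nu$ converge to an inner product adapted to $\theta$, and $\alpha_j^{(\nu)}\to\alpha_j$ weakly in $L^2(\mu_j)$.
\end{lemma}

\begin{proof}
Choose $\gamma_\nu\in GL_n(\CC)$ of norm one which is a scalar multiple of an isometry from the standard inner product to $h_\nu$, and which satisfies $\gamma_\nu e_j\gamma_\nu^{-1}=\theta_j^{(\nu)}$. The functions $\beta_j^{(\nu)}=\gamma_\nu^{-1}\alpha_j^{(\nu)}\gamma_\nu$ are bounded in $L^2$. Pass to a subsequence along which $\gamma_\nu\to\gamma\ne0$ and $\beta_j^{(\nu)}\to\beta_j$ weakly. Then $\beta_j=(1-e_j)\beta_je_j$, $\int\beta_j\,d\mu_j=0$ and $\int\beta_j^*\beta_j\,d\mu_j\le e_j$. In other words, $(e_j)$ is a splitting of the configuration $q_j(t)=\ran(e_j+\beta_j(t))$.

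Let $P_j^{(\nu)}(t)$ and $P_j(t)$ be the orthogonal projections onto $p_j^{(\nu)}(t)$ and $p_j(t)$. We have $(1-P_j^{(\nu)})\gamma_\nu(e_j+\beta_j^{(\nu)})=0$, and $P_j^{(\nu)}\to P_j$ boundedly and pointwise. Hence $\gamma q_j(t)\subset p_j(t)$. By parts (1) and (3) of Lemma \ref{defect}, $\df_p(\ran\gamma)\ge0$. Stability forces $\gamma$ to be invertible, and all the assertions follow with $\theta_j=\gamma e_j\gamma^{-1}$.
\end{proof}

We now introduce the spectral parameter. A \emph{stable family} over an open set $\Omega\subset\CC$ consists of $n\times k_j$ matrices $N_j(t,z)$, measurable in $t\in K_j$ and holomorphic in $z\in\Omega$, with two properties. First, they are bounded above and below, uniformly in $t$ and locally uniformly in $z$. Second, the configuration $p(z)$ given by $p_j(t,z)=\ran N_j(t,z)$ is stable for each $z\in\Omega$.

Near any $z_0\in\Omega$, the formula $N_j^+=(N_j(t,z_0)^*N_j)^{-1}N_j(t,z_0)^*$ defines a bounded left inverse of $N_j$, holomorphic in $z$. Put $\Lambda_j=\dot N_jN_j^+$. For a splitting $\theta$ of $p(z)$ set
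$$\Gamma(z,\theta)=\sum_j\int\Tr\big(\Lambda_j(t,z)J_j(t)\big)\,d\mu_j(t).$$
This does not depend on the choice of the left inverses.

Let $z$ range over a compact subset of $\Omega$. By Lemma \ref{compact}, the pairs $(z,\theta)$ form a compact set on which $\Gamma$ is continuous. Moreover, the adapted inner products are uniformly equivalent to the standard one, and the $\alpha_j$ are bounded in $L^2$. All constants in $O(\cdot)$ below are uniform on this set. For a function of $t$, the notation refers to the $L^2$ norm.

\begin{proposition}\label{two}
Let $\theta\ne\theta'$ be splittings of $p(z)$, and put $\delta=\max_j\|\theta_j-\theta_j'\|$. Then the $\alpha_j$ are essentially bounded, and for all $m\in M_n(\CC)$,
\begin{equation}\label{gap}
\|m\|\le O(\delta^{-2})\,\Big\|m-\sum_j\int\alpha_jm\alpha_j\,d\mu_j\Big\| .
\end{equation}
\end{proposition}

\begin{proof}
Primes indicate objects attached to $\theta'$. The adjoints $\alpha_j^*$ and $\alpha_j'^*$ are taken for $h$ and $h'$, respectively. In Step 1 we allow $\theta'=\theta$.

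\smallskip\noindent{\bf Step 1.} Regard a matrix $m$ as a map from $(V,h')$ to $(V,h)$, and use the corresponding Hilbert--Schmidt inner product. Expanding the square and using condition (3) of the definition, we find
\begin{equation}\label{CS}
\sum_j\int\|\alpha_jm-m\alpha_j'^*\|_2^2\,d\mu_j\le2\Re\Big\langle m-\sum_j\int\alpha_jm\alpha_j'\,d\mu_j,\ m\Big\rangle .
\end{equation}

Suppose that $\|m\|_2=1$ and $\alpha_jm=m\alpha_j'^*$ for all $j$. Then $\ran m$ is invariant under the $\alpha_j(t)$. Since $\alpha_j=\alpha_j\theta_j$, the space $\bigoplus_j\theta_j\ran m$ is invariant under all $\alpha_j(t)$ and $\theta_j$. By Lemma \ref{defect}(2) it equals $V$, so $\theta_jm$ maps onto $Y_j$. The same argument for $m^*$ shows that $m$ is injective on each $Y_j'$.

The corresponding right and left inverses can be taken $O(1)$. Indeed, the relation $\alpha_jm=m\alpha_j'^*$ passes to the limits provided by Lemma \ref{compact}, so a sequence of counterexamples would give a limit for which surjectivity or injectivity fails.

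\smallskip\noindent{\bf Step 2.} Put $\kappa=1-\sum\theta_j\theta_j'$. Then $\theta_j\kappa=\theta_j(1-\theta_j')$ and $\kappa\theta_j'=(1-\theta_j)\theta_j'$. In particular $\theta_j\kappa-\kappa\theta_j'=\theta_j-\theta_j'$, so $\kappa\ne0$. The idempotents $J_j$ and $J_j'$ have the same range, so $J_jJ_j'=J_j'$. This reads
\begin{equation}\label{quad}
\alpha_j\kappa\alpha_j'=\alpha_j\alpha_j'=(1-\theta_j)\theta_j'+(1-\theta_j)\alpha_j'-\alpha_j\theta_j' .
\end{equation}
Integrating and summing gives $\sum\int\alpha_j\kappa\alpha_j'\,d\mu_j=\kappa$. By \eqref{CS},
$$\alpha_j\kappa=\kappa\alpha_j'^* .$$
The left side of \eqref{quad} therefore equals $\kappa\alpha_j'^*\alpha_j'$. Now $\alpha_j'^*$ takes values in $Y_j'$, where $\kappa$ is injective by Step 1. Hence
$$\|\alpha_j'(t)\|^2\le C\big(1+\|\alpha_j(t)\|+\|\alpha_j'(t)\|\big),$$
with $C$ independent of $t$. By symmetry the same bound holds for $\|\alpha_j(t)\|^2$. Thus both functions are essentially bounded.

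\smallskip\noindent{\bf Step 3.} Let $\|m\|=1$ and $\eta=\|m-\sum\int\alpha_jm\alpha_j\,d\mu_j\|$. We must show that $\delta=O(\sqrt\eta)$. Since $\delta=O(1)$, we may assume that $\eta$ is small. By \eqref{CS} applied to the pair $(\theta,\theta)$,
$$\alpha_jm-m\alpha_j^*=O(\sqrt\eta).$$
Let $\kappa_0=\kappa/\|\kappa\|_2$, and let $\rho_j\colon Y_j\to V$ be a right inverse of $\theta_j\kappa_0$ of norm $O(1)$. Then $\alpha_j=\alpha_j\kappa_0\rho_j\theta_j=\kappa_0\alpha_j'^*\rho_j\theta_j$. Consequently
$$m=\kappa_0w+O(\eta),\qquad\text{where }w=\sum_j\int\alpha_j'^*\rho_j\theta_jm\alpha_j\,d\mu_j .$$
We have $w\theta_j=\theta_j'w$, and $\|w\|$ is bounded away from zero. Next,
$$\kappa_0(w\alpha_j^*-\alpha_j'^*w)=\kappa_0w\alpha_j^*-\alpha_j\kappa_0w=m\alpha_j^*-\alpha_jm+O(\eta)=O(\sqrt\eta).$$
The expression in parentheses takes values in $Y_j'$, so it is itself $O(\sqrt\eta)$ by Step 1. Let $\gamma$ be the adjoint of $w\colon(V,h)\to(V,h')$. Taking adjoints, we obtain
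$$\theta_j\gamma=\gamma\theta_j',\qquad J_j\gamma-\gamma J_j'=O(\sqrt\eta).$$
If $P_j(t)$ is the standard orthogonal projection onto $p_j(t,z)$, then $(1-P_j)J_j=0$ and $J_j'P_j=P_j$. Thus $(1-P_j)\gamma P_j=O(\sqrt\eta)$.

The seminorm $\gamma\mapsto\sum_j\|(1-P_j)\gamma P_j\|_{L^2}$ depends continuously on $z$, and by Lemma \ref{defect}(2) it vanishes only on scalars. Hence $\gamma=c+O(\sqrt\eta)$ for a scalar $c$, which is bounded away from zero because $\eta$ is small. Now $\theta_j\gamma=\gamma\theta_j'$ gives $\theta_j-\theta_j'=O(\sqrt\eta)$.
\end{proof}

\begin{theorem}\label{boundary}
Consider a stable family over $\Omega$, and suppose that
$$B_R(z)=[N_1(X_1^R,z)\ \cdots\ N_r(X_r^R,z)]$$
is invertible for all $R$ and all $z\in\Omega\setminus\RR$. Then every sequence $R\to\infty$ has a subsequence along which $g_R=\tau_n(B_R^{-1}\dot B_R)$ converges, pointwise on $\Omega\setminus\RR$ and in $L^1_{\rm loc}(\Omega)$, to a function $g$ with
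$$\bar\partial g=\pi f(x)\,dx .$$
Here $f\colon\Omega\cap\RR\to[0,\infty)$ is locally $1/3$-H\"older and is analytic wherever positive.
\end{theorem}

\begin{proof}
{\bf Step 1: the limit.} For nonreal $z$, Proposition \ref{exist} gives a splitting $\theta^R(z)$ of the configuration $p_j(\varphi_j^R(t),z)$, holomorphic in $z$. Since $\dot B_R=\sum\Lambda_j(X_j^R,z)B_Re_j$, we have
$$g_R(z)=\sum_j\tau_n\big(\Lambda_j(X_j^R,z)\Pi_j\big)=\sum_j\int\Tr\big(\Lambda_j(\varphi_j^R(t),z)J_j^R(t,z)\big)\,d\mu_j(t).$$
Lemma \ref{compact} applies whenever $R_\nu\to\infty$ and nonreal points $z_\nu$ converge to a point of $\Omega$, real or not. So, for each compact $Z\subset\Omega$, the functions $\theta^R$ and $g_R$ are uniformly bounded on $Z\setminus\RR$ for large $R$. By Montel's theorem, a subsequence of $\theta^R$ converges on $\Omega\setminus\RR$ to a holomorphic function $\theta(z)$. By Lemma \ref{compact} again, $\theta(z)$ is a splitting of $p(z)$, and $g_R(z)\to g(z):=\Gamma(z,\theta(z))$. The convergence holds in $L^1_{\rm loc}$ by the uniform bound.

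The subharmonic function $u_R=\tau_n(\log|B_R|)$ of Theorem \ref{brown} belongs to $W^{1,1}_{\rm loc}$. Hence $g_R=2\partial u_R$ as distributions on $\Omega$, and $\bar\partial g_R\ge0$. It follows that $\bar\partial g\ge0$.

\smallskip\noindent{\bf Step 2: local branches.} Let $\theta\ne\theta'$ be splittings of $p(z_0)$, at distance $\delta$. Let $\mathfrak m$ be the space of matrices $m$ with $\theta_jm\theta_j=0$ for all $j$. Every system of complementary idempotents near $\theta$ can be written as $(1+m)\theta_j(1+m)^{-1}$ with a small $m\in\mathfrak m$: let $m\theta_j$ be the map whose graph over $Y_j$ is the range of the $j$-th idempotent.

Let $J_j(t;z,m)$ be the idempotent with range $(1+m)^{-1}p_j(t,z)$ and kernel $\ker\theta_j$. It equals $\tilde N(\theta_j\tilde N)^{-1}\theta_j$, where $\tilde N=(1+m)^{-1}N_j(t,z)$ and $\theta_j\tilde N$ is regarded as a map to $Y_j$. Since $\alpha_j$ is essentially bounded, this is a holomorphic function of $(z,m)$ near $(z_0,0)$ with values in $L^\infty(\mu_j)$. Its differential at $(z_0,0)$ is
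\begin{equation}\label{diff}
dJ_j=(1-J_j)(\Lambda_j\,dz-dm)J_j .
\end{equation}
If $(1+m)\theta(1+m)^{-1}$ is a splitting of $p(z)$, then the $\mathfrak m$-valued function
$$\Phi(z,m)=\sum_j\int J_j(t;z,m)\,d\mu_j(t)-1$$
vanishes. By \eqref{diff}, at $(z_0,0)$ we have $\partial_z\Phi=O(1)$, and $\partial_m\Phi$ is the map $m\mapsto-m+\sum\int\alpha_jm\alpha_j\,d\mu_j$. Its inverse is $O(\delta^{-2})$ by \eqref{gap}.

By the implicit function theorem, all pairs near $(z_0,\theta)$ which consist of a point $z$ and a splitting of $p(z)$ lie on one holomorphic branch $m(z)$, and $\dot m(z_0)=O(\delta^{-2})$. The formula for $\Gamma$, applied to $(1+m)J_j(t;z,m)(1+m)^{-1}$, defines a holomorphic function along this branch. By \eqref{diff} and the $L^2$ bound on $J_j$, its derivative at $z_0$ is also $O(\delta^{-2})$.

\smallskip\noindent{\bf Step 3: boundary values.} Fix $x\in\Omega\cap\RR$. By Lemma \ref{compact}, the cluster set of $\theta(z)$ as $z\to x$ from above is a nonempty compact set of splittings of $p(x)$. It is connected. If $p(x)$ has more than one splitting, each of them is isolated, by Step 2. In all cases, then, the cluster set is a single point $\theta^+(x)$. Define $\theta^-(x)$ in the same way from below.

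Thus $\theta$ and $g$ extend continuously to the real line from each side, with $g^\pm(x)=\Gamma(x,\theta^\pm(x))$. Consequently $\bar\partial g=\pi f\,dx$, where $f=(g^--g^+)/2\pi i$ is continuous. By Step 1, $f\ge0$.

Put $\delta(x)=\max_j\|\theta_j^+(x)-\theta_j^-(x)\|$. If $f(x)>0$, then $\delta(x)>0$. Wherever $\delta>0$, Step 2 shows that $\theta^\pm$ and $f$ are analytic, with derivatives $O(\delta^{-2})$.

\smallskip\noindent{\bf Step 4: the H\"older bound.} We have
$$J_j^+-J_j^-=J_j^+(1-J_j^-)=J_j^+\theta_j^+(1-\theta_j^-)(1-J_j^-).$$
The $L^1$ norm of this function is $O(\delta)$, so $f=O(\delta)$. On a compact interval, Step 3 shows that $\delta^3$ is Lipschitz, with a constant $C$, say. Take $x<y$ in this interval. If $\delta(x)^3\le2C(y-x)$, then both $f(x)$ and $f(y)$ are $O((y-x)^{1/3})$. Otherwise $\delta^3\ge C(y-x)$ on $[x,y]$, so that $f'=O((y-x)^{-2/3})$ there. In both cases $f(y)-f(x)=O((y-x)^{1/3})$.
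\end{proof}

\section{Reduction to stable families}

Let $F$ be a finite extension of $\CC(z)$, viewed as the field of meromorphic functions on a compact Riemann surface $\Sigma$. We shall replace $F$ by a finite extension finitely many times. A statement holds for \emph{generic} $\zeta\in\Sigma$ if it holds outside a finite set. This set will never depend on $R$.

Put $\mathcal O_j=F[t]$ if $K_j$ is infinite. If $K_j$ is finite, let $\mathcal O_j$ be the ring of functions $K_j\to F$. A \emph{column matrix} is $B=[N_1\ \cdots\ N_r]$, where $N_j\in M_{n\times k_j}(\mathcal O_j)$ and $\sum k_j=n$. For $t\in K_j$, let $p_j(t)\subset F^n$ be the span of the columns of $N_j(t)$. We say that $B$ is
\begin{itemize}
\item \emph{admissible} if, for generic $\zeta$ with $z(\zeta)\notin\RR$, the operators $B_R(\zeta)=[N_j(X_j^R,\zeta)]_j$ are invertible for all $R$;
\item \emph{reduced} if, whenever $K_j$ is infinite, $N_j$ has a left inverse over $F[t]$ and the leading coefficient vectors of its columns are linearly independent;
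\item \emph{reducible} if, after an extension of $F$, there are a subspace $U\ne0,F^n$ and integers $k_j'\ge0$ with sum $\dim U$ such that $\dim(p_j(t)\cap U)\ge k_j'$ for all $j$ and all $t\in K_j$.
\end{itemize}
If $B$ is admissible, then $N_j$ has rank $k_j$ over $F(t)$ when $K_j$ is infinite, and rank $k_j$ at every $t\in K_j$ when $K_j$ is finite. We abbreviate $g_R[B]=\tau_n(B_R^{-1}\dot B_R)$.

\begin{proposition}\label{factor}
Let $B$ be admissible. After an extension of $F$, there are finitely many admissible, reduced, irreducible column matrices $B^{(b)}$, finitely many nonconstant $\lambda_a\in F$ with indices $j(a)$ for which $K_{j(a)}$ is infinite, and an element $e\in F$, with the following properties.
\begin{enumerate}
\item For generic $\zeta$ with $z(\zeta)\notin\RR$, we have $\lambda_a(\zeta)\notin K_{j(a)}$, and for all large $R$,
$$g_R[B]=\sum_bg_R[B^{(b)}]+\sum_a\int\frac{\dot\lambda_a\,d\mu_{j(a)}(t)}{\lambda_a-\varphi_{j(a)}^R(t)}+e .$$
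\item For generic $\zeta$ the following holds. If $A_1,\dots,A_r$ are Hermitian matrices of the same size with spectra in $K_1,\dots,K_r$, and $\lambda_a(\zeta)$ is an eigenvalue of $A_{j(a)}$, then $[N_j(A_j,\zeta)]_j$ is singular.
\item If all $K_j$ are infinite, then $B$ is a product of square matrices over $F\langle x\rangle$ in which each $B^{(b)}$, bordered by identity blocks, occurs as a separate factor.
\end{enumerate}
\end{proposition}

\begin{proof}
We use two operations.

The first makes $B$ reduced. Suppose that $K_j$ is infinite. The intersection of $F[t]^n$ with the $F(t)$-span of the columns of $N_j$ is a direct summand of $F[t]^n$. Choose a basis of it for which the sum of the degrees is minimal, and let $\tilde N_j$ be the matrix of this basis. It has a left inverse. Its leading coefficient vectors are independent, since a relation between them would allow us to lower a degree. We have $N_j=\tilde N_jD_j$ with $D_j$ square over $F[t]$. If $K_j$ is finite, take $\tilde N_j=N_j$ and $D_j=I$. Then $B=\tilde B\operatorname{diag}(D_j)$. Both factors are invertible whenever $B_R(\zeta)$ is, so $\tilde B$ is admissible.

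Extend $F$ so that each $\det D_j$ splits into linear factors in $t$, and record its nonconstant roots, with multiplicity, among the $\lambda_a$. Invertibility of $D_j(X_j^R,\zeta)$ for all $R$ shows that these roots avoid $K_j$. The contribution of $D_j$ to $g_R[B]$ is
$$\int\partial_z\log\det D_j(\varphi_j^R(t))\,d\mu_j(t),$$
which has the form required in (1).

The second operation applies when $B$ is reduced and reducible. The matrix $N_j(t)$, taken modulo $U$, has rank at most $k_j-k_j'$ at every $t\in K_j$. If $K_j$ is infinite, the same bound holds over $F(t)$, so the kernel of $N_j$ modulo $U$ is a direct summand of $F[t]^{k_j}$ of rank at least $k_j'$. Thus there is $C_j\in GL_{k_j}(\mathcal O_j)$ such that the first $k_j'$ columns of $N_jC_j$ take values in $U$. For finite $K_j$ we choose $C_j$ pointwise. Let $C\in GL_n(F)$ carry $U$ onto the span of the first coordinate vectors. After a permutation of its columns, $CB\operatorname{diag}(C_j)$ is block upper triangular. Its two diagonal blocks are admissible column matrices of smaller size. For large $R$, the contributions of $C$ and the $C_j$ to $g_R$ are fixed elements of $F$.

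We alternate the two operations. The process stops, by induction on $n$. The quantity $g_R$ is additive over products and over the diagonal blocks of a triangular matrix, which gives (1). The determinant is multiplicative in the same situations, which gives (2). Finally, (3) follows from
$$\begin{pmatrix}B'&*\\0&B''\end{pmatrix}=\begin{pmatrix}I&0\\0&B''\end{pmatrix}\begin{pmatrix}I&*\\0&I\end{pmatrix}\begin{pmatrix}B'&0\\0&I\end{pmatrix}.$$
\end{proof}

\begin{proposition}\label{generic}
Let $B$ be admissible, reduced and irreducible. Then, for generic $\zeta$, the subspaces $p_j(t,\zeta)=\ran N_j(t,\zeta)$ form a stable configuration $p(\zeta)$.
\end{proposition}

\begin{proof}
Remove finitely many points from $\Sigma$ to obtain a curve $\Sigma^\circ$ on which the coefficients are regular and $N_j(t,\zeta)$ is injective for all $t\in K_j$. Fix $0<d<n$, and let $\mathrm{Gr}_d$ be the Grassmannian of $d$-dimensional subspaces of $\CC^n$. For $t\in K_j$, the function
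$$\psi_{j,t}(\zeta,U)=\dim(p_j(t,\zeta)\cap U)$$
is upper semicontinuous in the Zariski topology of $\Sigma^\circ\times\mathrm{Gr}_d$. For fixed $(\zeta,U)$, it takes its minimum over $K_j$ at all but finitely many $t$. Recall also that a Zariski closed subset of $\Sigma^\circ\times\mathrm{Gr}_d$ projects either onto $\Sigma^\circ$ or onto a finite set.

We first find one point at which $p(\zeta)$ is stable. For integers $k'=(k_j')$ with sum $d$, let $Z(k')$ be the closed set on which $\psi_{j,t}\ge k_j'$ for all $j$ and all $t\in K_j$. If $Z(k')$ projected onto $\Sigma^\circ$, it would contain an irreducible curve dominating $\Sigma^\circ$. Over the function field of this curve, $B$ would be reducible. So every $Z(k')$ has finite projection. Choose $\zeta$ outside these projections, for all $d$ and $k'$, such that all $B_R(\zeta)$ are invertible.

Suppose that $\df_{p(\zeta)}(U)\ge0$ for some $U\ne0,\CC^n$. For large $R$, the function $\psi_{j,t}(\zeta,U)$ is minimal at all $t\in K_j$ with $|t|>R$. Thus $U$ also has nonnegative defect for the truncated configuration $p_j(\varphi_j^R(t),\zeta)$. By Proposition \ref{exist}(2), there are integers $k_j'$ with sum $\dim U$ such that $\psi_{j,t}(\zeta,U)=k_j'$ for $\mu_j$-almost all $t\in(-R,R)$. By upper semicontinuity in $t$, we get $\psi_{j,t}(\zeta,U)\ge k_j'$ on $K_j\cap(-R,R)$. The same $k'$ occurs for arbitrarily large $R$, so $(\zeta,U)\in Z(k')$. This is a contradiction, and $p(\zeta)$ is stable.

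Next, if $\mu_j^c$ denotes the continuous part of $\mu_j$, then
$$\int\psi_{j,t}\,d\mu_j(t)=\mu_j^c(\RR)\min_{t\in K_j}\psi_{j,t}+\sum_t\mu_j(\{t\})\psi_{j,t}.$$
This is a uniform limit of upper semicontinuous functions taking finitely many values, so it is upper semicontinuous. Hence the set $\{(\zeta,U):\df_{p(\zeta)}(U)\ge0\}$ is Zariski closed. Its projection misses the point found above, and is therefore finite.
\end{proof}

For infinite $K_j$, divide each column of $N_j$ by $(t+i)^k$, where $k$ is the degree of that column. Since $B$ is reduced, for generic $\zeta$ the resulting matrix is continuous and injective on $\RR\cup\{\infty\}$. This rescaling changes neither $p(\zeta)$ nor $g_R[B]$. Thus, away from finitely many points, each $B^{(b)}$ defines a stable family to which Theorem \ref{boundary} applies.

\section{The main result}

If $I$ is an interval and $\lambda\colon I\to\RR$ is continuous and strictly monotone, we write $\lambda^*\mu$ for the measure $A\mapsto\mu(\lambda(A))$ on $I$.

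\begin{theorem}\label{main}
Let $X_1,\dots,X_r$ be free selfadjoint random variables with arbitrary distributions $\mu_1,\dots,\mu_r$, and let $P\in M_\ell(\CC\langle x\rangle)$ be selfadjoint. There is a finite set $S\subset\RR$ such that, on each component $I$ of $\RR\setminus S$,
\begin{equation}\label{dec}
\ell\,\mu_P=\sum_a\lambda_a^*\mu_{j(a)}+\sum_bf_b(x)\,dx .
\end{equation}
Both sums are finite, and
\begin{enumerate}
\item each $\lambda_a\colon I\to\RR$ is an analytic algebraic function whose derivative does not vanish;
\item each $f_b\colon I\to[0,\infty)$ is locally H\"older continuous with exponent $1/3$, and is analytic wherever positive.
\end{enumerate}
In particular, if none of the $\mu_j$ has a singular continuous part, then neither does $\mu_P$.
\end{theorem}

\begin{proof}
The matrix $B$ of Lemma \ref{lin} is admissible over $\CC(z)$, because $P(X^R)$ is bounded and selfadjoint. Since $U_1$ and $U_2$ do not depend on $z$,
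$$g_R[B](z)=\tau_\ell\big((z-P(X^R))^{-1}\big)\longrightarrow\ell\,G_{\mu_P}(z)\qquad(z\notin\RR).$$
Apply Proposition \ref{factor} to $B$. Let $E\subset\Sigma$ be a finite set containing all the exceptional points of Section 4, the poles of $e$, and the poles and critical points of $z$ and of the $\lambda_a$. Put $S=z(E)\cap\RR$.

For a component $I$ of $\RR\setminus S$, choose a simply connected domain $\Omega$ which avoids $z(E)$ and satisfies $\Omega\cap\RR=I$. Choose a holomorphic inverse of $z$ over $\Omega$. All our functions on $\Sigma$ now become functions on $\Omega$. Apply Theorem \ref{boundary} to the $B^{(b)}$, using a common subsequence. Letting $R\to\infty$ in Proposition \ref{factor}(1), we obtain
$$\ell\,G_{\mu_P}=\sum_bg_b+\sum_a\dot\lambda_a\,G_{\mu_{j(a)}}\circ\lambda_a+e\qquad\text{on }\Omega\setminus\RR .$$
Every term is locally integrable on $\Omega$, and we apply $\bar\partial/\pi$. The term $g_b$ gives $f_b\,dx$, and $e$ gives zero. The term with index $a$ gives the pullback of $\mu_{j(a)}$ by the locally conformal map $\lambda_a$. This pullback is carried by $I$, because $\lambda_a(\Omega\setminus\RR)$ does not meet $K_{j(a)}$.

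If $\lambda_a$ is real on $I$, the pullback is $\lambda_a^*\mu_{j(a)}$. Otherwise the algebraic function $\lambda_a(z)-\overline{\lambda_a(\bar z)}$ has only finitely many zeros in $I$. We add these to $S$ and discard the term. This proves \eqref{dec}. The last assertion holds because each $\lambda_a$ is a diffeomorphism onto its image.
\end{proof}

Terms of the first kind cannot be avoided for matrix coefficients, as $P=\operatorname{diag}(x_1,x_2)$ shows. For scalar coefficients they occur only in a degenerate situation.

\begin{theorem}\label{scalar}
Let $P\in\CC\langle x\rangle$ be selfadjoint. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There are an index $j$ and a nonconstant real polynomial $q$ such that $P(A_1,\dots,A_r)$ and $q(A_j)$ have the same characteristic polynomial, for all Hermitian matrices $A_i$ of a common size with spectra in $K_i$. In this case $\mu_P$ is the image of $\mu_j$ under $q$.
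\item[(b)] The first sum in \eqref{dec} can be omitted. Thus $\mu_P$ has finitely many atoms and no singular continuous part, and its density is locally $1/3$-H\"older outside $S$.
\end{enumerate}
Consequently, $\mu_P$ has a singular continuous part if and only if {\rm(a)} holds for some $j$ such that $\mu_j$ has one.

Suppose that all $K_i$ are infinite and that $P$ is not a polynomial in a single variable. Then {\rm(b)} holds. If moreover $P$ is not composite, the density of $\mu_P$ on $\RR\setminus S$ is analytic wherever positive.
\end{theorem}

\begin{proof}
If Proposition \ref{factor} produces no $\lambda_a$, then (b) holds. Otherwise fix $\lambda=\lambda_a$ and $j=j(a)$, and recall that $K_j$ is infinite. The map $\lambda$ from $\Sigma$ to the Riemann sphere is onto. So, for all $t$ in a cofinite subset $K'$ of $K_j$, we can choose $\zeta_t\notin E$ with $\lambda(\zeta_t)=t$. By Proposition \ref{factor}(2) and Lemma \ref{lin}, $z(\zeta_t)$ is an eigenvalue of $P(A)$ whenever $t\in K'$ is an eigenvalue of $A_j$.

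Matrices of size one show that $z(\zeta_t)=q(t)$, where $q(t)$ is the value of $P$ at $x_j=t$ and $x_i=c_i$ for $i\neq j$. The polynomial $q$ is real. It is nonconstant, because the $\zeta_t$ are distinct and $z$ has finite fibres.

Now let $A_j$ have size $\nu$ and eigenvalues $t_1,\dots,t_\nu\in K'$ for which the $q(t_k)$ are distinct. These $\nu$ numbers are then all the eigenvalues of $P(A)$. Such tuples $(t_k)$ are Zariski dense in $\CC^\nu$. If we fix the eigenvectors of $A_j$ and the other matrices, equality of the two characteristic polynomials is a polynomial identity in $(t_k)$. It therefore holds for all $(t_k)$, and we have proved the first statement in (a).

To identify $\mu_P$ when this statement holds, take uniformly bounded diagonal matrices with entries in $K_i$ whose eigenvalue distributions converge to that of $X_i^R$. Conjugate them by independent Haar unitaries. By asymptotic freeness \cite{VDN}, $P(X^R)$ and $q(X_j^R)$ have the same moments. Now let $R\to\infty$. The criterion for a singular continuous part follows, since $q$ is a local diffeomorphism outside a finite set.

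Suppose next that all $K_i$ are infinite and that (a) holds. By Zariski density, $\Tr P(A)^2=\Tr q(A_j)^2$ for all Hermitian tuples. Let $P'$ be the homogeneous component of $P$ of highest degree in the variables other than $x_j$. If this degree is positive, scaling these variables gives $\Tr P'(A)^2=0$. As $P'$ is selfadjoint, it then vanishes on Hermitian matrices of all sizes, which is impossible. So $P$ is a polynomial in $x_j$ alone. This shows that no $\lambda_a$ occurs under the hypotheses of the last paragraph of the theorem.

Finally, assume also that $P$ is not composite. Then $P-z$ is irreducible in $F\langle x\rangle$, since a factorization would specialize at generic $\zeta$ and contradict Theorem \ref{bertini}. By Proposition \ref{factor}(3) and Lemma \ref{atom}, all the $B^{(b)}$ except at most one are invertible over $F\langle x\rangle$. Add the poles of their inverses to $E$. For these indices $g_R[B^{(b)}]$ is holomorphic throughout $\Omega$, so $f_b=0$. At most one term remains in \eqref{dec}.
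\end{proof}

\begin{remark}
Alternative (a) holds for $P=x_2x_1x_2$ when $K_2=\{-1,1\}$. In general it forces the commutative polynomial $P(t_1,\dots,t_r)$ to agree on $K_1\times\dots\times K_r$ with a nonconstant polynomial in one coordinate. Thus (b) holds for the commutator $i(x_1x_2-x_2x_1)$ and for the anticommutator $x_1x_2+x_2x_1$ whenever neither $\mu_1$ nor $\mu_2$ is a point mass.
\end{remark}

\begin{corollary}\label{ac}
Let $P\in\CC\langle x\rangle$ be selfadjoint. If the $\mu_j$ have no atoms and $P$ is not a polynomial in a single variable, then $\mu_P$ is absolutely continuous. If the $\mu_j$ are absolutely continuous, then so is $\mu_P$ for every nonconstant $P$.
\end{corollary}

\begin{proof}
For the first statement, Theorem \ref{scalar} leaves only atoms to be excluded. Replace $X_j$ by the function of $X_j$ equal to $t$ for $|t|\le R$ and to $1/t$ otherwise. The new variables are bounded and have no atoms, so Theorem \ref{noatoms} applies to them. As in Section 2, the distribution function of $\mu_P$ is then a uniform limit of continuous functions. The second statement follows from the first, the case of one variable being elementary.
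\end{proof}

We end with the free additive convolution, for which $S$ can be written down.

\begin{corollary}\label{sum}
Suppose that neither $\mu_1$ nor $\mu_2$ is a point mass. Then the set
$$S=\{b+c:\mu_1(\{b\})+\mu_2(\{c\})\ge1\}$$
is finite. On $\RR\setminus S$, the measure $\mu_1\boxplus\mu_2$ has a density which is locally $1/3$-H\"older and analytic wherever positive. The exponent cannot be increased.
\end{corollary}

\begin{proof}
The masses of the atoms $b$ and $c$ occurring in the definition of $S$ are bounded away from zero, so $S$ is finite. Take
$$B(z)=\begin{pmatrix}x_1-z&x_2\\1&-1\end{pmatrix},$$
and divide each column by $t+i$ as in Section 4. The operators $B_R(z)$ are invertible for nonreal $z$, and $g_R\to G_{\mu_1\boxplus\mu_2}$.

A line $U\subset\CC^2$ equals $p_1(b)=\CC(b-z,1)$ for at most one $b$, and it equals $p_2(c)=\CC(c,-1)$ for at most one $c$. If both occur, then $z=b+c$ and $\df(U)=\mu_1(\{b\})+\mu_2(\{c\})-1$. Otherwise $\df(U)<0$. We thus have a stable family over $\CC\setminus S$, and Theorem \ref{boundary} applies.

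For sharpness, let $\mu_1=\frac12(\delta_{-1}+\delta_1)$ and let $\mu_2$ be the standard semicircle law, so that $S$ is empty. By \cite{Biane}, $G_{\mu_1\boxplus\mu_2}(z)=z-\omega(z)$, where $\omega$ maps the upper half-plane into itself and $\omega^3/(\omega^2-1)=z$. Hence the density is comparable to $|x|^{1/3}$ near $0$.
\end{proof}

\medskip\noindent MSC: primary 46L54; secondary 47A10, 60B20.

\begin{thebibliography}{99}

\bibitem{AEK} Alt, J., Erd\H os, L., Kr\"uger, T.: The Dyson equation with linear self-energy: spectral bands, edges and cusps. Doc. Math. {\bf 25} (2020); arXiv:1804.07752.

\bibitem{And} Anderson, G. W.: Preservation of algebraicity in free probability. arXiv:1406.6664.

\bibitem{ACSY} Arizmendi, O., C\'ebron, G., Speicher, R., Yin, S.: Universality of free random variables: atoms for non-commutative rational functions. arXiv:2107.11507.

\bibitem{BM} Banna, M., Mai, T.: H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information. J. Funct. Anal. {\bf 279} (2020); arXiv:1809.11153.

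\bibitem{BES} Bao, Z., Erd\H os, L., Schnelli, K.: On the support of the free additive convolution. J. Anal. Math. {\bf 142}, 323--348 (2020).

\bibitem{Bel08} Belinschi, S. T.: The Lebesgue decomposition of the free additive convolution of two probability distributions. Probab. Theory Related Fields {\bf 142}, 125--150 (2008).

\bibitem{Bel14} Belinschi, S. T.: $L^\infty$-boundedness of density for free additive convolutions. Rev. Roumaine Math. Pures Appl. {\bf 59}, 173--184 (2014).

\bibitem{BBH1} Belinschi, S. T., Bercovici, H., Ho, C.-W.: On the convergence of Denjoy--Wolff points. arXiv:2203.16728.

\bibitem{BBH2} Belinschi, S. T., Bercovici, H., Ho, C.-W.: Regularity for free multiplicative convolution on the unit circle. arXiv:2205.07114.

\bibitem{BBL} Belinschi, S. T., Bercovici, H., Liu, W.: The atoms of the free additive convolution of two operator-valued distributions. arXiv:1903.09002.

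\bibitem{BMS} Belinschi, S. T., Mai, T., Speicher, R.: Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem. J. Reine Angew. Math. {\bf 732}, 21--53 (2017).

\bibitem{BV93} Bercovici, H., Voiculescu, D.: Free convolution of measures with unbounded support. Indiana Univ. Math. J. {\bf 42}, 733--773 (1993).

\bibitem{BV98} Bercovici, H., Voiculescu, D.: Regularity questions for free convolution. Oper. Theory Adv. Appl. {\bf 104}, 37--47 (1998).

\bibitem{Biane} Biane, P.: On the free convolution with a semi-circular distribution. Indiana Univ. Math. J. {\bf 46}, 705--718 (1997).

\bibitem{Brown} Brown, L. G.: Lidski\u\i's theorem in the type II case. In: Geometric methods in operator algebras (Kyoto, 1983), Pitman Res. Notes Math. Ser. {\bf 123}, 1--35 (1986).

\bibitem{Bulk} Bulk universality for polynomials of Wigner matrices. Preprint, arXiv:2612.10014 (2026).

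\bibitem{CS} Charlesworth, I., Shlyakhtenko, D.: Regularity of polynomials in free variables. arXiv:1408.0580.

\bibitem{Cohn} Cohn, P. M.: Free ideal rings and localization in general rings. Cambridge University Press (2006).

\bibitem{Haa} Haagerup, U.: On Voiculescu's $R$- and $S$-transforms for free non-commuting random variables. Fields Inst. Commun. {\bf 12}, 127--148 (1997).

\bibitem{Ji} Ji, H. C.: Regularity properties of free multiplicative convolution on the positive line. Int. Math. Res. Not. {\bf 2021}, 4522--4563.

\bibitem{King} King, A. D.: Moduli of representations of finite-dimensional algebras. Quart. J. Math. Oxford {\bf 45}, 515--530 (1994).

\bibitem{Leh} Lehner, F.: On the computation of spectra in free probability. J. Funct. Anal. {\bf 183}, 451--471 (2001).

\bibitem{MSY} Mai, T., Speicher, R., Yin, S.: The free field: zero divisors, Atiyah property and realizations via unbounded operators. arXiv:1805.04150.

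\bibitem{Mor} Moreillon, P.: Density of the free additive convolution of multi-cut measures. arXiv:2209.15607.

\bibitem{SS} Shlyakhtenko, D., Skoufranis, P.: Freely independent random variables with non-atomic distributions. Trans. Amer. Math. Soc. {\bf 367} (2015); arXiv:1305.1920.

\bibitem{VDN} Voiculescu, D. V., Dykema, K. J., Nica, A.: Free random variables. CRM Monograph Series {\bf 1}, Amer. Math. Soc. (1992).

\bibitem{Vol} Vol\v ci\v c, J.: Free Bertini's theorem and applications. Proc. Amer. Math. Soc. {\bf 148} (2020); arXiv:1908.08948.

\end{thebibliography}

\end{document}
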